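\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\AM}{AM}
\DeclareMathOperator{\GM}{GM}

\begin{document}

\title[The tight reverse Minkowski inequality]{Theta functions, paths of quadratic forms, and the tight reverse Minkowski inequality up to dimension 512}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Regev and Stephens-Davidowitz asked whether $\Z^n$ has the largest theta function, at every scale, among lattices with no sublattice of determinant less than one. We prove that it does, uniquely, for all $n\le 512$. The main tool holds in every dimension: it is a semiconcavity theorem for a variational problem on increasing paths of quadratic forms. We deduce sharp bounds for integral lattices and for Epstein zeta functions in the same range of dimensions.
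\end{abstract}

\maketitle

\section{Introduction}

For a lattice $L\subset\R^n$ of rank $n$ and a positive definite matrix $G$, put
\[
\Theta_L(G)=\sum_{x\in L}e^{-\pi x\cdot Gx},\qquad \Theta_L(t)=\Theta_L(tI).
\]
The lattice $\Z$ gives Jacobi's function
\[
\theta(t)=\sum_{k\in\Z}q^{k^2}=\prod_{m=1}^\infty(1-q^{2m})(1+q^{2m-1})^2,\qquad q=e^{-\pi t}.
\]
Write $\det L$ for the covolume. A lattice is \emph{weakly stable} if all its sublattices, of all ranks, have determinant at least $1$. It is \emph{stable} if in addition $\det L=1$.

The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS24} says that $\Theta_L(t)\le 3/2$ when $L$ is weakly stable and $t\ge100(\log n+2)^2$; see \cite{LRR} for a recent approach through log-concave measures. They asked whether the tight inequality
\begin{equation}\label{tight}
\Theta_L(t)\le\theta(t)^n
\end{equation}
holds for all weakly stable $L$ and all $t>0$. They proved it for $t\ge(n+2)/2\pi$, and by duality this gives every $t$ when $n\le4$. An analogue for the Epstein zeta function is proved in \cite{ERS}. Both proofs show that there are no local maxima. That cannot be done for all $t$, since local maxima exist in dimension $32$ \cite{HMTVZ}.

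For all $t$, the inequality is also known for some integral unimodular lattices. Kominers proved it for those of rank at most $32$ and for even ones of rank $40$ \cite{K1}, and for those built from binary self-dual codes \cite{K2}. Shi, Dai and Sol\'e treated the extremal ones \cite{SDS}. Our main result makes no integrality assumption.

\begin{theorem}\label{thm_main}
Let $n\le512$, let $L\subset\R^n$ be weakly stable, and let $t>0$. Then $\Theta_L(t)\le\theta(t)^n$, with equality only if $L$ is isometric to $\Z^n$.
\end{theorem}

Every integral lattice is weakly stable. So we obtain the following cases of a conjecture from \cite{RS26}.

\begin{corollary}\label{cor_integral}
For $n\le512$ and $t>0$, the lattice $\Z^n$ is the unique maximizer of $\Theta_L(t)$ among integral lattices of rank $n$.
\end{corollary}

Let $\zeta(L,s)$ denote the meromorphic continuation of $\sum_{x\in L\setminus 0}|x|^{-2s}$. The next inequality is proved in \cite{ERS} for $s>n/2$.

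\begin{corollary}\label{cor_zeta}
If $L$ is stable of rank $n\le512$, then $\zeta(L,s)\le\zeta(\Z^n,s)$ for all $s>0$ with $s\ne n/2$.
\end{corollary}

We do not settle \eqref{tight} for $n>512$. However, the main tool has no restriction on $n$. To state it, fix a lattice $M\subset\R^n$ and $t>0$. Let $\xi\in M$ be random, with probability proportional to $e^{-\pi t|\xi|^2}$. For $\beta\in\R$ and a positive definite matrix $c$, set
\[
N(\beta,c)=\sum_{y\in M^*}e^{-\pi y\cdot cy}\,\E\cos(2\pi\beta\,\xi\cdot y).
\]
Given $T>0$ and $c_0\succ0$, consider the piecewise $C^1$ paths of symmetric matrices $c(\tau)$ with $c(0)=c_0$ and $\dot c\succ0$, and define
\[
W(\beta)=\sup_{c(\cdot)}\Big(\int_0^T\log\big(N(\beta,c)\det\dot c\big)\,d\tau-\Tr c(T)\Big).
\]

\begin{theorem}\label{thm_concave}
The function $W$ is smooth, has period $1$, and satisfies
\[
W''(\beta)\le4\pi\,\E|\xi|^2 .
\]
The supremum is attained by a real-analytic path along which $\dot c\preceq I$ and $N(\beta,c)\det\dot c$ is equal to the constant $N(\beta,c(T))$.
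\end{theorem}

Two ideas in the proofs are borrowed. The induction that reduces the problem to a local maximum in the interior of the set of stable lattices comes from Shapira and Weiss \cite{SW} and from \cite{RS24}. The passage to the sum and difference of two independent samples goes back to Ginibre \cite{Gin}, and was applied to lattices in \cite{RS17}. Section \ref{section_applications} contains the proof of Corollary \ref{cor_zeta} and some further consequences.

\section{Proofs}

We write $\AM$ and $\GM$ for the arithmetic and geometric means of $n$ numbers, and $\|\cdot\|$ for the Hilbert--Schmidt norm. Put
\[
f=\log\theta,\qquad a=-f'/\pi,\qquad z(t)=\pi t\,a(t),\qquad \varphi(t)=\Big(t\frac{d}{dt}\Big)^2f(t).
\]
If $k\in\Z$ has probability $q^{k^2}/\theta(t)$, then $a=\E k^2$ and $\varphi=\pi^2t^2\Var(k^2)-z$.

\begin{lemma}\label{lem_theta}
\begin{enumerate}
\item For $t\ge1/4$ we have $a\le f\le2q$, and $e^{\pi t}f(t)$ is increasing.
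\item We have $z(t)+z(1/t)=1/2$ and $\varphi(t)=\varphi(1/t)>0$. Thus $f(e^s)$ is convex in $s$, and $z$ is decreasing. For $t\ge1$ we have $a\ge 2q/(1+2q)$ and $\varphi\le(\pi t-1)z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product formula gives
\[
f=2\sum_{m\text{ odd}}\frac{q^m}{m(1+q^m)},\qquad a=2\sum_{m\text{ odd}}\frac{q^m}{(1+q^m)^2}.
\]
For $t\ge1/4$ we have $q<0.46$, so
\[
\frac{f-a}{2q^2}\ge\frac1{(1+q)^2}-\frac{2q}3-\frac{q^3}{1-q^2}>0.
\]
Hence $e^{\pi t}f(t)$ increases to its limit $2$. This proves (1).

For $t\ge1$ we have $a\ge1-1/\theta\ge2q/(1+2q)>13q^3$ and $a\le\E k^4\le(1+13q^3)a$. Therefore $a(1-a)\le\Var(k^2)\le a$, which gives $0<\varphi\le(\pi t-1)z$. The two symmetries follow from $\theta(1/t)=\sqrt t\,\theta(t)$.
\end{proof}

We need three known facts about the Gaussian weight $e^{-\pi x\cdot Qx}$ on a lattice $\Lambda$ and on its cosets. The first two follow from Poisson summation, and the third is proved in \cite[\S3]{RS17}.
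\begin{enumerate}
\item[(G1)] The mass of $\Lambda+u$ is at most that of $\Lambda$, with equality only for $u\in\Lambda$. The Gaussian distribution on $\Lambda$ has a positive characteristic function.
\item[(G2)] The Gaussian distribution on $\Lambda$ has covariance matrix at most $(2\pi Q)^{-1}$.
\item[(G3)] The covariance matrix of the Gaussian distribution on $\Lambda+u$ is at least that of the Gaussian distribution on $\Lambda$.
\end{enumerate}
In particular, $1\le N(\beta,c)\le N(0,c)=\Theta_{M^*}(c)$.

\begin{lemma}\label{lem_cumulant}
Let $X$ have a centered Gaussian distribution on a lattice, and let $w,y\in\R^n$ be linear functions of $X$. Put $K=\E ww^T$, $C=\E yy^T$ and $Y=\E wy^T$. For $\Pi\succ0$ put $\hat Y=\Pi^{1/2}Y\Pi^{-1/2}$. Then
\[
\Var(w\cdot y)\le\Cov(w\cdot\Pi w,\ y\cdot\Pi^{-1}y)+\Tr(KC)-\|\hat Y\|^2 .
\]
\end{lemma}

\begin{proof}
Replacing $w,y$ by $\Pi^{1/2}w,\Pi^{-1/2}y$, we may take $\Pi=I$. Let $\Lambda$ be the lattice and let $X'$ be an independent copy of $X$. The vectors $X+X'$ and $X-X'$ lie in the same class modulo $2\Lambda$. By the parallelogram law, they are independent and identically distributed once that class is given.

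For linear forms $l_1,l_2$, let $m(l_1,l_2)$ be the conditional expectation of $(l_1l_2)(X+X')$ given the class. Expanding $\E[(l_1l_2)(X+X')\,(l_3l_4)(X-X')]$ shows that the fourth cumulant of $X$ satisfies
\[
2\cum(l_1,l_2,l_3,l_4)=\Cov\big(m(l_1,l_2),m(l_3,l_4)\big).
\]
The cumulant is symmetric in its four arguments, so
\[
\sum_{i,j}\big(\cum(w_i,w_i,y_j,y_j)-\cum(w_i,y_i,w_j,y_j)\big)
=\frac14\sum_{i,j}\Var\big(m(w_i,y_j)-m(w_j,y_i)\big).
\]
The right side is nonnegative. The left side equals
\[
\Cov(|w|^2,|y|^2)-2\|Y\|^2-\Var(w\cdot y)+\Tr(KC)+\Tr(Y^2).
\]
Since $\Tr(Y^2)\le\|Y\|^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_concave}]
Periodicity is clear. Poisson summation in $\xi$ gives
\[
N(\beta,c)=\frac1{\Theta_{M^*}(1/t)}\sum_{x,y\in M^*}\exp\big(-\pi|x+\beta y|^2/t-\pi y\cdot cy\big).
\]
Expectations involving $x$ and $y$ will refer to these positive weights. Put $C=\E yy^T$, so that $\nabla_c\log N=-\pi C$. The Euler--Lagrange equations and boundary conditions are
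\begin{equation}\label{EL}
\dot c=\Pi^{-1},\qquad\dot\Pi=-\pi C,\qquad c(0)=c_0,\qquad\Pi(T)=I .
\end{equation}
Along a solution, $\log N-\log\det\Pi$ is constant. By (G2),
\begin{equation}\label{apriori}
I\preceq\Pi\preceq I+T(2c_0)^{-1},\qquad c_0\preceq c\preceq c_0+TI .
\end{equation}

We first bound the second variation at a solution of \eqref{EL}. Vary $\beta$ with velocity $s\in\R$, and vary the path with symmetric velocity $Z(\tau)$, where $Z(0)=0$. Set
\[
w=\frac st(x+\beta y)+\frac12Zy,\qquad\hat Z=\Pi^{1/2}\dot Z\Pi^{1/2},
\]
and use the notation of Lemma \ref{lem_cumulant}. The second variation is
\[
\mathcal Q(s,Z)=\int_0^T\Big(4\pi^2\Var(w\cdot y)-\frac{2\pi s^2}t\Tr C-\|\hat Z\|^2\Big)d\tau .
\]
On the other hand, \eqref{EL} and Lemma \ref{lem_cumulant} give
\begin{align*}
\frac d{d\tau}\Tr(\Pi K)&=-\pi\Tr(CK)-\pi\Cov(w\cdot\Pi w,\ y\cdot\Pi^{-1}y)+\Tr(\hat Z\hat Y^T)\\
&\le-\pi\Var(w\cdot y)-\pi\|\hat Y\|^2+\Tr(\hat Z\hat Y^T).
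\end{align*}
Multiply by $4\pi$, complete the square, and use $-\pi\Tr C=\Tr\dot\Pi$. The result is
\[
\mathcal Q(s,Z)\le\Big[\Tr\Pi\Big(\frac{2s^2}tI-4\pi K\Big)\Big]_0^T-\int_0^T\|\hat Z-2\pi\hat Y\|^2d\tau .
\]
At $\tau=0$ we have $Z=0$, so (G2) shows that the expression in square brackets is nonnegative there. At $\tau=T$ we have $\Pi=I$. Conditioning on $y$ and applying (G3) gives $\Tr K\ge s^2t^{-2}\,\E|\xi^*|^2$, where $\xi^*\in M^*$ has weight $e^{-\pi|\xi^*|^2/t}$. Differentiating Poisson's formula gives $2\pi t\,\E|\xi|^2+2\pi t^{-1}\E|\xi^*|^2=n$. Hence
\begin{equation}\label{second}
\mathcal Q(s,Z)\le4\pi s^2\,\E|\xi|^2-\int_0^T\|\hat Z-2\pi\hat Y\|^2d\tau .
\end{equation}

Next we show that \eqref{EL} has exactly one solution. Suppose that $(Z,\delta\Pi)$ solves the linearized equations, with $\beta$ fixed, $Z(0)=0$ and $\delta\Pi(T)=0$. Integration by parts gives $\mathcal Q(0,Z)=\Tr(Z\,\delta\Pi)(T)=0$. By \eqref{second} we get $\hat Z=2\pi\hat Y$, that is, $\dot Z=\pi ZC\Pi^{-1}$. So $Z=0$ and $\delta\Pi=-\Pi\dot Z\Pi=0$.

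Thus the map $\Pi(0)\mapsto\Pi(T)$ has invertible differential at every solution. By \eqref{apriori}, the set of solutions is proper over the connected space of parameters $(\beta,c_0,T)$ with $T\ge0$. The number of solutions is therefore constant, and it is $1$ when $T=0$. The solution is real-analytic in $\tau$ and smooth in the parameters.

Let $V(c_0,T)$ be the value of the functional at this solution. We check in the classical way that it is the supremum. The first variation formula gives $\nabla_{c_0}V=-\Pi(0)$. Differentiating $V(c(\tau),T-\tau)$ along the solution then gives
\begin{align*}
\partial_TV&=\log N-\log\det\Pi(0)-n\\
&=\max_{P\succ0}\big(\log N+\log\det P+\Tr(P\,\nabla_{c_0}V)\big).
\end{align*}
So along any admissible path, $\frac d{d\tau}V(c(\tau),T-\tau)+\log(N\det\dot c)\le0$. Since $V(c,0)=-\Tr c$, integration shows that $W=V$.

Finally, the first variation in the path vanishes, so $W''(\beta)=\mathcal Q(1,\partial_\beta c)$. The bound follows from \eqref{second}.
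\end{proof}

Since $W(0)=W(1)$, the theorem implies
\begin{equation}\label{slope}
W(0)-W(\beta)\le2\pi\beta\,\E|\xi|^2\qquad(0\le\beta\le1).
\end{equation}
As $\beta\to0$, this becomes a statement about $\Theta_M$ alone.

\begin{lemma}\label{lem_paths}
Suppose that $\det M=1$. For each small $\beta>0$ there is a path of matrices $G(\tau)$, $0\le\tau\le\tau_1$, with eigenvalues $t+4/\rho_i(\tau)^2$, where the $\rho_i$ are smooth, $\dot\rho_i>0$ and $\rho_i(0)=2\beta$, with the following property. If
\[
J=\int_0^{\tau_1}\Big(\frac{\Theta_M(G)}{\Theta_M(t)}\Big)^{1/n}\GM(\dot\rho_i)\,d\tau,\qquad R=\GM\big(\rho_i(\tau_1)-2\beta\big),
\]
then, as $\beta\to0$, we have $J\to\infty$ and $R\le J+\frac{2\pi}n\E|\xi|^2+o(1)$.
\end{lemma}

\begin{proof}
Take $c_0=\beta^4I$, $T=1/\beta$ and $\tau_1=\sqrt\beta$. Let $c(\tau)$ be the optimal path for $W(\beta)$, and let $v^n\ge1$ be the constant value of $N\det\dot c$. By Rellich's theorem, the eigenvalues $c_i$ and the eigenvectors can be chosen analytic in $\tau$. The $\dot c_i$ are the diagonal entries of $\dot c$ in the eigenbasis, so $\dot c_i>0$ and $\det\dot c\le\prod\dot c_i$. Put $\rho_i=2\sqrt{c_i}/\beta$ and $G=tI+\beta^2c^{-1}$.

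We claim that $v\to1$. Write $M^*=A\Z^n$ and $A^TcA=P^TP$ with $P$ triangular. Summing one coordinate at a time and using (G1) gives $\Theta_{M^*}(c)\le\prod\theta(P_{ii}^2)$. By Weyl's majorant theorem and the convexity of $f(e^s)$, this is at most the product of $\theta$ over the eigenvalues of $A^TcA$. Hence $N\le\prod\theta(\gamma c_i)$, where $\gamma>0$ depends only on $A$. H\"older's inequality gives
\[
vT\le\int_0^T\GM\big(\theta(\gamma c_i)\dot c_i\big)d\tau\le\int_0^{T+\beta^4}\theta(\gamma r)\,dr=T+O(1),
\]
which proves the claim.

We now build a competitor for $W(0)$, with the same $c_0$ and $T$. On $[0,\tau_1]$, let its square root move affinely from $\beta^2I$ to $c(\tau_1)^{1/2}$. After $\tau_1$, let it agree with $c$. On the first interval use $N(0,c)\ge(\det c)^{-1/2}$, which follows from Poisson summation. On the second use $N(0,c)\ge N(\beta,c)$. We obtain
\[
W(0)-W(\beta)\ge n\tau_1\log\frac{\beta R}{v\tau_1}.
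\]
Together with \eqref{slope}, this gives $R\le v\beta^{-1/2}+\frac{2\pi}n\E|\xi|^2+o(1)$.

It remains to show that $v\beta^{-1/2}\le J+o(1)$. Apply Poisson summation in $y$, complete the square in $\xi$, and use (G1):
\begin{align*}
(\det c)^{1/2}\,\Theta_M(t)\,N(\beta,c)&=\sum_{\xi,\eta\in M}e^{-\pi t|\xi|^2-\pi(\eta-\beta\xi)\cdot c^{-1}(\eta-\beta\xi)}\\
&\le\Theta_M(G)\,\Theta_M\big((c+\beta^2t^{-1}I)^{-1}\big).
\end{align*}
On $[0,\tau_1]$ we have $c\preceq2\sqrt\beta\,I$, so the last factor is $1+O(\beta)$. Therefore
\[
v\beta^{-1/2}=\beta^{-1}\int_0^{\tau_1}(N\det\dot c)^{1/n}d\tau\le(1+O(\beta))J .\qedhere
\]
\end{proof}

For the main theorem we use the following standard facts; see \cite[\S2]{RS24} and \cite[\S2]{ERS}.
\begin{enumerate}
\item[(S1)] The stable lattices form a compact subset of the space of lattices of determinant $1$, preserved by duality. A lattice $L$ on its boundary has a proper nonzero primitive sublattice $L'$ such that $L'$ and $L/L'$ are stable.
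\item[(S2)] Every weakly stable lattice is mapped onto a stable one by a linear map of norm at most $1$.
\item[(S3)] Every lattice has a filtration by primitive sublattices whose successive quotients are stable lattices scaled by factors $\sqrt{s_1}<\dots<\sqrt{s_r}$.
\end{enumerate}
By (G1) we also have $\Theta_L(t)\le\Theta_{L'}(t)\Theta_{L/L'}(t)$ for primitive $L'$, with equality only if $L$ is the orthogonal sum of $L'$ and $L/L'$.

\begin{proof}[Proof of Theorem \ref{thm_main}]
We use induction on $n$, the case $n=1$ being clear. By (S2) it suffices to treat stable lattices. Let $\mu\ge0$ be the supremum of $\log\Theta_M(t)-nf(t)$ over stable $M$ and $t>0$. This difference is invariant under $(M,t)\mapsto(M^*,1/t)$, and it tends to $0$ uniformly as $t\to\infty$. So the supremum is attained.

Let $(M,t)$ be any maximizer. If $M$ lies on the boundary, then (S1) and the induction hypothesis give $\mu=0$ and $M\cong\Z^n$. We therefore suppose that $M$ is an interior point, and derive a contradiction. By duality we may assume $t\ge1$. Let $\lambda\ge1$ be the least squared length of a nonzero vector of $M$. From now on, $q,a,z,\varphi$ without an argument are evaluated at $t$.

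\smallskip
\emph{Step 1: lower bounds for $\lambda$.}
For $G$ near $tI$, the lattice $G^{1/2}M$ is a multiple of a stable lattice. So $\log\Theta_M(G)\le nf((\det G)^{1/n})+\mu$, with equality at $tI$. Differentiate along $G=te^{sS}$, with $S$ symmetric. This gives $\E\xi\xi^T=aI$ and
\begin{equation}\label{hessian}
\Var(\pi t\,\xi\cdot S\xi)-\pi t\,\E|S\xi|^2\le\varphi\,(\Tr S)^2/n .
\end{equation}
As in \cite{RS24}, summing over an orthonormal basis of the traceless $S$ gives
\[
\E\big[\,|\xi|^2\big(\pi t|\xi|^2-\tfrac{n+2}2\big)\big]\le0 .
\]
Hence $\pi t-1<n/2$, and Lemma \ref{lem_theta} gives $\varphi/n\le z/2$.

Let $x_0$ be a shortest vector of $M$. Put $\ell=t\lambda$ and $z^*=z(1/t)=\frac12-z\ge z$. The pair $(M^*,1/t)$ is also an interior maximizer, so \eqref{hessian} applies to it with $S=x_0x_0^T/\lambda$. The random variable that appears is $\pi j^2/\ell$, where $j=\xi^*\cdot x_0$ is an integer, and its mean is $z^*$. Since $j^4\ge j^2$, we get $\pi z^*/\ell\le z^*+z^{*2}+\varphi/n$. Consequently
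\begin{equation}\label{min1}
\frac\pi{t\lambda}\le\min\Big(\frac32-z+\frac{\pi t-1}n,\ \ \frac32+\frac{2z^2}{1-2z}\Big).
\end{equation}

For $t\ge1.55$ we apply \eqref{hessian} to $(M,t)$ with the same $S$, and get $\E(\pi t\,\xi\cdot S\xi)^2\le z(\frac32+z)$. Given the class of $\xi$ modulo $\Z x_0$, we have $\pi t\,\xi\cdot S\xi=\pi\ell r^2$, where $r$ runs over a coset of $\Z$ with weight $e^{-\pi\ell r^2}$. The total weight is at most $\theta(t)$. Some point of the coset has $\frac12\le|r|\le1$, and there $r^4e^{-\pi\ell r^2}\ge e^{-\pi\ell}$, because $\pi\ell\ge4$. Using $z<0.075$ and $a\,\theta(t)\le2.001q$, we find
\[
\pi\ell^2e^{-\pi\ell}\le3.16\,tq .
\]
If $\ell\le t+\frac15$, the left side is at least $\pi e^{-\pi/5}(t+\frac15)^2q>3.26\,tq$. Therefore
\begin{equation}\label{min2}
\lambda\ge1+\frac1{5t}\qquad(t\ge1.55).
\end{equation}

\smallskip
\emph{Step 2: an upper bound for $\Theta_M(G)$.}
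For $G\succ0$ with eigenvalues $g_1\le\dots\le g_n$, put
\[
B(G)=\sum_if(g_i),\qquad D(G)=B(G)+\mu-\log\Theta_M(G).
\]
Then $D(tI)=0$, and we claim that $D\ge0$ everywhere. Apply (S3) to $G^{1/2}M$, and list the $s_j$ with multiplicities equal to the ranks of the quotients. We have $\log\Theta_M(G)\le\sum f(s_j)+\mu$. This is the definition of $\mu$ if $r=1$, and follows from the induction hypothesis if $r>1$. Since $M$ is stable, a sublattice of $G^{1/2}M$ of rank $k$ has squared determinant at least $g_1\cdots g_k$. So $(\log s_j)$ is majorized by $(\log g_i)$, and the convexity of $f(e^s)$ proves the claim.

The absence of short vectors improves this when $B$ is small. Let $G\succeq tI$ and $1\le m\le10$, and put $h=\pi^{-1}\log m<3/4$. Lemma \ref{lem_theta}(1) gives $B(G-hI)\le mB(G)$, so
\[
\Theta_M(G)-1\le m^{-\lambda}\big(\Theta_M(G-hI)-1\big)\le m^{-\lambda}\big(e^{\mu+mB(G)}-1\big).
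\]
Since $\mu\ge0$, it follows that
\begin{equation}\label{deficit}
1-e^{-D}\ge B\,\delta_\lambda(B),\qquad
\delta_\lambda(B):=\max_{1\le m\le10}\frac{1-e^{-B}\big(1+m^{-\lambda}(e^{mB}-1)\big)}B .
\end{equation}
Each numerator is concave in $B$ and vanishes at $0$, and it is identically zero for $m=1$. So $\delta_\lambda(B)$ is nonnegative, nonincreasing in $B$, and nondecreasing in $\lambda$. Taking $G=tI$ shows that $\delta_\lambda(B)=0$ for $B\ge nf(t)$.

\smallskip
\emph{Step 3: comparison along the paths.}
We prove that
\begin{equation}\label{key}
\mathcal I(\lambda):=\int_0^2\delta_\lambda(B)\,\chi(B)\,dB\le122.4\,n\,e^{-4\pi t},\qquad
\chi(B)=\Big(\frac\pi{\log(45/B)}\Big)^{3/2}.
\end{equation}
Define
\[
\omega(\rho)=\frac{\theta(t+4/\rho^2)}{\theta(t)},\qquad p(\rho)=\int_0^\rho\omega,\qquad\kappa=\int_0^\infty(1-\omega).
\]
Since $\int_0^\infty(1-e^{-4\pi k^2/\rho^2})d\rho=2\pi|k|$, we have $\kappa=2\pi\,\E|k|$. The difference $\sigma=2\pi a-\kappa=2\pi\,\E(k^2-|k|)$ comes only from the terms with $|k|\ge2$, and satisfies
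\begin{equation}\label{sigma}
\theta(t)\,\sigma\le8.001\pi q^4,\qquad n\sigma/\kappa\le512\cdot2.001q^3<0.0828 .
\end{equation}

Take the paths of Lemma \ref{lem_paths}, and let $J(\tau)$ be the integral defining $J$, taken up to time $\tau$. Put
\[
p_i=p(\rho_i),\qquad u_i=p_i+\kappa,\qquad U=\GM(u_i),\qquad H=U-\kappa-J(\tau).
\]
Then $\dot J=e^{-D/n}\GM(\dot p_i)$. With $\nu_i=\dot p_i/u_i$ we therefore have
\begin{equation}\label{Hdot}
\dot H=U\big(\AM(\nu_i)-e^{-D/n}\GM(\nu_i)\big)\ge0,\qquad H(0)\ge0 .
\end{equation}
Also, by H\"older's inequality,
\begin{equation}\label{holder}
J(\tau)\le\GM\big(p_i-p(2\beta)\big)\le\GM(p_i).
\end{equation}

We first bound $H(\tau_1)$. The mean of $\omega$ over $[2\beta,\rho]$ is at most $1-\gamma'/(1+\rho)$, for a constant $\gamma'>0$. By \eqref{holder}, $(J/R)^n\le1-\gamma'/(1+\rho_i(\tau_1))$ for each $i$. Since $R\le J+O(1)$ and $J\to\infty$, every $\rho_i(\tau_1)$ is at least a constant times $J$. Now $u_i=\rho_i+O(1/\rho_i)$, so $U(\tau_1)=R+o(1)$. As $\E|\xi|^2=na$, Lemma \ref{lem_paths} gives
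\begin{equation}\label{Hend}
H(\tau_1)\le\sigma+o(1).
\end{equation}

This keeps the $u_i$ close together at all times. Indeed, by \eqref{holder},
\[
J(\tau)\le U\GM(1-\kappa/u_i)\le U-\kappa\AM(U/u_i).
\]
Since $\sum\log(u_i/U)=0$, it follows that
\[
\sum_i\Big(\frac U{u_i}-1+\log\frac{u_i}U\Big)\le\frac{nH}\kappa\le\frac{n\sigma}\kappa+o(1).
\]
Every term on the left is nonnegative, and $1/1.55-1+\log1.55>0.0834$. So \eqref{sigma} shows that $u_i\le1.55\,U$ when $\beta$ is small.

We now improve \eqref{Hdot}. Put $d=1-e^{-D}$. If $\alpha_i\ge0$ and $\sum\alpha_i=1$, then $\prod(1-d\alpha_i)\ge1-d$, so $\AM((1-d\alpha_i)\nu_i)\ge e^{-D/n}\GM(\nu_i)$. Hence $\dot H\ge\frac{Ud}n\sum\alpha_i\nu_i$. Write $y_i=4/\rho_i^2$ and $b_i=f(t+y_i)$, so that $B=\sum b_i$, and let $b_i'=db_i/dp_i>0$. Choosing $\alpha_i$ proportional to $b_i'u_i$ gives
\begin{equation}\label{Hdot2}
\dot H\ge\frac{d\,\dot B}{1.55\,n\sum b_i'} .
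\end{equation}
By Lemma \ref{lem_theta}(1),
\[
b_i'=\frac{\pi a(t+y_i)\,y_i^{3/2}}{\omega(\rho_i)}\le\pi\theta(t)\,b_iy_i^{3/2},\qquad\sum_ib_ie^{\pi y_i}\le2nq<45 .
\]
For $x\ge0$ and $x_1\ge3/2$ we have
\[
x^{3/2}\le x_1^{3/2}+\tfrac32x_1^{1/2}(e^{x-x_1}-1).
\]
To see this, note that the only local minima of the right side minus the left side are at $x=0$ and $x=x_1$, and both values are nonnegative. For $B\le2$, take $x=\pi y_i$ and $x_1=\log(45/B)$, multiply by $b_i$ and sum. This gives $\sum b_iy_i^{3/2}\le B/\chi(B)$. Combining this with \eqref{deficit} and \eqref{Hdot2}, we obtain
\[
\dot H\ge\frac{\delta_\lambda(B)\chi(B)\,\dot B}{1.55\,\pi n\,\theta(t)}\qquad(B\le2).
\]
Along the path, $B$ increases from $o(1)$ to $nf(t)-o(1)$, and $\delta_\lambda$ vanishes beyond $nf(t)$. Integrating, using \eqref{Hend} and letting $\beta\to0$, we get $\mathcal I(\lambda)\le1.55\,\pi n\,\theta(t)\sigma$. Now \eqref{key} follows from \eqref{sigma}.

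\smallskip
\emph{Step 4: the contradiction.}
The following table gives lower bounds. In the last four columns we take $m=\min(10,x/B)$ in \eqref{deficit}, with $x=2,2,1,\frac12$ respectively.
\[
\begin{array}{c|c|cccc}
B&\chi&\delta_{2.25}&\delta_2&\delta_{1.5}&\delta_{1.3}\\\hline
0.01&0.228&&&&\\
0.05&0.313&0.906&0.85&0.58&0.35\\
0.1&0.368&0.864&0.79&0.45&0.22\\
0.2&0.441&0.759&0.64&0.27&0.09\\
0.3&0.496&0.643&0.50&0.16&\\
0.4&0.542&0.537&0.39&0.09&\\
0.5&0.583&0.444&0.30&0.04&\\
0.6&0.620&0.362&0.22&&\\
0.7&0.655&0.292&0.16&&\\
0.8&0.688&0.231&&&\\
0.9&0.719&0.180&&&\\
1.0&0.749&0.138&&&\\
1.1&0.778&0.102&&&\\
1.2&0.807&0.074&&&\\
1.3&&0.051&&&
\end{array}
\]
On each interval between consecutive rows, bound $\chi$ below by its value at the left end and $\delta_\lambda$ by its value at the right end. This gives
\[
\mathcal I(2.25)>0.222,\quad\mathcal I(2)>0.124,\quad\mathcal I(1.5)>0.035,\quad\mathcal I(1.3)>0.0099 .
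\]
By Lemma \ref{lem_theta}, $z$ is decreasing, and
\[
z(1)=\tfrac14,\qquad z(1.05)>0.226,\qquad0.184<z(1.15)<0.195,\qquad z(1.28)<0.1443 .
\]
Inserting these in \eqref{min1} gives the lower bounds for $\lambda$ in the next table. The first two rows use the first term of the minimum, and the other rows use the second.
\[
\begin{array}{c|c|c|c|c}
t&n&\lambda\ge&\mathcal I(\lambda)>&122.4\,ne^{-4\pi t}<\\\hline
{[1,\,1.05]}&76\le n\le512&2.25&0.222&0.219\\
{[1.05,\,1.15]}&76\le n\le512&2&0.124&0.117\\
{[1,\,1.15]}&n\le75&1.5&0.035&0.033\\
{[1.15,\,1.28]}&n\le512&1.5&0.035&0.034\\
{[1.28,\,1.55]}&n\le512&1.3&0.0099&0.0065
\end{array}
\]
Every row contradicts \eqref{key}.

Finally let $t\ge1.55$, and put $\varepsilon=1/(5t)<0.13$. By \eqref{min2}, the numerator in \eqref{deficit} for $m=10$ is at least $(1-e^{-B})(1-10^{-\varepsilon}e^{9B})$. Hence $\delta_\lambda(\varepsilon/10)\ge1.25\,\varepsilon$. Integrating over $[\varepsilon/100,\varepsilon/10]$ gives
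\[
\mathcal I(\lambda)\ge\frac{0.0045}{t^2}\Big(\frac\pi{\log(22500\,t)}\Big)^{3/2}.
\]
At $t=1.55$ this bound exceeds $3\cdot10^{-4}$, while $122.4\cdot512\,e^{-4\pi t}<2.2\cdot10^{-4}$. The ratio of the first quantity to the second increases with $t$. So \eqref{key} fails here too, and no maximizer is an interior point.
\end{proof}

The hypothesis $n\le512$ is needed because two small quantities compete in \eqref{key}. The loss $\sigma$ per dimension does not depend on $n$, whereas the gain from the absence of short vectors is of order $1/n$, up to a logarithm. Sharper numerical estimates would increase the range, but they would not give all $n$.

\section{Applications}\label{section_applications}

Throughout this section $n\le512$.

If $L$ is stable, then $\Theta_L(t)-\theta(t)^n$ decays rapidly both as $t\to0$ and as $t\to\infty$. Hence the identity
\[
\pi^{-s}\Gamma(s)\big(\zeta(L,s)-\zeta(\Z^n,s)\big)=\int_0^\infty\big(\Theta_L(t)-\theta(t)^n\big)t^{s-1}dt
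\]
extends from $s>n/2$ to all $s$. The integrand is nonpositive, which proves Corollary \ref{cor_zeta}.

Similarly, Bernstein's theorem shows that $\Z^n$ maximizes $\sum_{x\ne0}g(|x|^2)$ among weakly stable lattices for every completely monotone $g$. For $g(r)=(r+b)^{-s}$ with $s>n/2$ and $b\ge0$, this removes the condition $b\le(2s-n)/(n+2)$ of \cite{ERS} in our range of dimensions.

There is also a sharp statement for arbitrary lattices. We have $\theta(s)\le\theta(1)\max(1,s^{-1/2})$ for all $s>0$. Applying Theorem \ref{thm_main} to the quotients in (S3), we find that every lattice $L\subset\R^n$ satisfies
\[
\max_{L'\subset L}\frac1{\det L'}\ \le\ \Theta_L(1)\ \le\ \theta(1)^n\max_{L'\subset L}\frac1{\det L'},
\]
where the zero sublattice has determinant $1$. The lower bound is Poisson summation, and the upper bound is attained by $\Z^n$.

Finally, the ratio $\theta(t)^n/\Theta_L(t)$ is the secrecy function of a unimodular lattice in wiretap coding; see \cite{SDS}. By Corollary \ref{cor_integral}, it is greater than $1$ at every $t$ unless $L\cong\Z^n$.

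\end{document}
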